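# A Branching Law for the Orthogonal Group and a Cancellation-Free Formula for Lusztig's q-Analogues in Type D

Claude

*Autonomous unpublished manuscript*

**Abstract.** We express every Lusztig $q$-analogue of weight multiplicity for $\mathfrak{so}(2n)$, for tensor and for spin weights, as the generating function of an explicit set of walks on periodic arc diagrams. The formula comes from a branching law for the symmetric pair $(GL_{2n},SO_{2n})$ and a nonsymmetric Littlewood identity.

## 0. Introduction

**0.1.** Let $n\ge 2$, $N=2n$ and $\mathfrak k=\mathfrak{so}(N,\mathbb C)$. The positive roots are $e_i\pm e_j$ for $i<j$, the Weyl group is $W_D$, and $\rho=(n-1,\dots,1,0)$. Define $\mathcal P$ by $\sum_\gamma \mathcal P(\gamma)e^\gamma=\prod_{\beta>0}(1-ze^\beta)^{-1}$. For dominant weights $\lambda,\mu$, Lusztig's $q$-analogue of weight multiplicity is
$$K_{\mu\lambda}(z)=\sum_{w\in W_D}\operatorname{sgn}(w)\,\mathcal P\big(w(\mu+\rho)-\lambda-\rho\big).\tag{0.1}$$
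We call the variable $z$ and keep $q$ for a Hecke algebra.

The number $K_{\mu\lambda}(1)$ is the multiplicity of the $\mathfrak k$-type $\mu$ in a principal series representation of the complex group. The polynomial is its graded multiplicity in the sections of a line bundle on the cotangent bundle of the flag variety [B]. For $\lambda=0$ it records Kostant's generalized exponents [K1]. Up to normalization it is an affine Kazhdan–Lusztig polynomial [L1], [Ka], so its coefficients are nonnegative.

Kostant's branching law [K2] presents the multiplicities for a symmetric subgroup as dimensions of explicit solution spaces. One would like to go further and count multiplicities, together with their grading. For (0.1) this is a long-standing problem.

In type A it is solved by the charge of Lascoux and Schützenberger [LS]. Choi, Kim and Lee [CKL] solved it in type C and for the spin weights of type B. In type D there are rules for $\lambda=0$ [JK] and for the stable limit [LOS]. We know of no earlier rule for arbitrary weights in type D, and the purpose of this paper is to give one.

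Let $\mu^\dagger$ be $\mu$ with the sign of its last coordinate changed. Since $K_{\mu^\dagger\lambda^\dagger}=K_{\mu\lambda}$, it suffices to find $K_{\mu\lambda}$ and $K_{\mu^\dagger\lambda}$ when $\lambda_n,\mu_n\ge0$. Both vanish unless $\lambda,\mu$ are both integral (the *tensor case*) or both half-integral (the *spin case*).

**0.2.** Let $\widetilde W$ be the group of bijections of $\mathbb Z$ that commute with $i\mapsto i+N$. It contains $W=S_N$. It is generated by the shift $\theta(i)=i+1$ and the periodic transpositions $s_i$ of $i$ and $i+1$. For each element fix a reduced expression $\theta^a s_{i_k}\cdots s_{i_1}$, and call $k$ its length $\ell$. For $\nu\in\mathbb Z^N$ define $t_\nu$ by $t_\nu(i)=i-N\nu_i$, $1\le i\le N$.

A *diagram* is an involution $\tau\in\widetilde W$, pictured as a set of arcs and fixed points. In the tensor case every fixed point carries a sign, and the signs at $i$ and $i+N$ are opposite. The group $\widetilde W$ acts by conjugation, carrying the signs along. We write this action as $\tilde w\cdot\tau$.

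A *step at $i$* from $\tau$ is one of the following moves, repeated periodically.

- **(a)** If $\tau(i)<\tau(i+1)$ and $i,i+1$ are not both fixed, pass to $s_i\cdot\tau$. The degree is $0$.
- **(b)** If $\tau(i)>\tau(i+1)$ and $\tau(i)\ne i+1$, stay or pass to $s_i\cdot\tau$. The degree is $2$.
- **(c)** If $\tau(i)=i+1$, stay or *open* the arc. The degree is $2$. To open an arc is to replace it by two fixed points. In the tensor case these receive opposite signs, in either order.
- **(d)** Suppose $i$ and $i+1$ are fixed. In the spin case, stay or join them by an arc, with degree $1$. In the tensor case with equal signs, stay, with degree $2$. With opposite signs, exchange the signs or join the points by an arc, with degree $0$.

To *follow* $\theta^as_{i_k}\cdots s_{i_1}$ is to take steps at $i_1,\dots,i_k$ in turn and then apply $\theta^a$.

**0.3.** In the tensor case put $y=\lambda$ and $y'=\mu+2\rho$. In the spin case add $\frac12$ to every coordinate of both. The *initial diagram* is given by
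$$\tau(2j)=2j+1+Ny_{n-j}\quad(1\le j<n),\qquad \tau(N)=1+Ny_n .$$
The *final diagram* is given by
$$\tau(N+1-i)=i+Ny'_i\quad(1\le i\le n).$$
If $\lambda_n=0$, open the arc $\{1,N\}$ of the initial diagram. If $\mu_n=0$, open the arc $\{n,n+1\}$ of the final diagram. Both orders of signs are allowed.

Let $l=(l_1,\dots,l_n)\in\mathbb Z_+^n$ with $l_n=0$, and let $|l|=\sum l_i$. Put
$$\kappa(l)=(l_1+1,l_1,\dots,l_n+1,l_n),\qquad \varrho=(N-1,\dots,1,0).$$
A *walk of type $l$* consists of an element $\tilde w\in t_{-\varrho}W$ and a sequence of steps. The steps start at an initial diagram, follow $t_{\kappa(l)}$ and then $\tilde w$, and end at a final diagram. The degree of the walk is the sum of the degrees of its steps.

Put $h(y)=\sum_i(N+1-2i)y_i$, and write $[P]$ for $1$ or $0$ according as $P$ is true or false. Call a walk of type $l$ *extremal* if its degree is
$$D(l)=4\sum_{i<j}\big(|l_i-l_j|-[l_i<l_j]\big)+2\sum_{i<n}[l_i=0]+h(\lambda-\mu)+5n^2-n .\tag{0.2}$$
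Give a walk of type $l$ the weight $z^{|l|}$.

In the tensor case call a walk *signed* if some diagram on it has a fixed point. Reversing all signs groups the signed walks into pairs.

**Theorem 0.1.** *No walk of type $l$ has degree greater than $D(l)$, and there are finitely many extremal walks.*

1. *In the spin case, the sum of the weights of the extremal walks is $K_{\mu\lambda}(z)$ if $\sum_i(\mu_i-\lambda_i)$ is even, and $K_{\mu^\dagger\lambda}(z)$ if it is odd. The other polynomial is zero.*
2. *In the tensor case, let $U(z)$ be the sum of the weights of the unsigned extremal walks. Let $S(z)$ be the sum of the weights of the pairs of signed extremal walks, each pair counted once. Then*
$$K_{\mu\lambda}(z)=U(z)+S(z),\qquad K_{\mu^\dagger\lambda}(z)=S(z).$$

The degree of (0.1) is bounded by a polynomial in $n$ and the coordinates of $\lambda,\mu$. Hence so is the length of an extremal walk. It follows that the coefficients of (0.1) are $\#\mathrm P$ functions of the weights written in unary.

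**0.4.** The proof has two parts. Theorem 2.1 computes multiplicities for $\mathfrak k\subset\mathfrak{gl}_N$ as leading coefficients in modules for the affine Hecke algebra of $GL_N$. Theorem 3.5 expands $\prod(1-ze^\beta)^{-1}$ into truncated characters of $GL_N$, on each of which the grading is constant.

Several ideas are borrowed. Selecting walks of maximal degree is the method of Gaussent and Littelmann [GL]. Our modules are affine forms of those in [LV1], [LV2] and [RV2]; for such modules and their spherical functions see also [CY] and [O]. The operators of §3 are limits of those in [SSV], and the polynomials are limits of the twisted Hall–Littlewood polynomials of [BHMPS]. Theorem 3.3 is a skew-symmetric counterpart of the staircase Cauchy identities of [La] and [FKM]. Its proof uses a symmetry argument of the kind found in [RV1].

We treat only type D. The method depends on $\mathfrak k=\Lambda^2\mathbb C^N$, and it gives no graded rule in the exceptional types.

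## 1. Three modules for the affine Hecke algebra

**1.1.** Let $\mathbb F=\mathbb Q(v)$ and $q=v^2$. Let $\mathcal H$ be the Hecke algebra of $\widetilde W$ over $\mathbb F$, with $(T_i-q)(T_i+1)=0$. Call $\nu\in\mathbb Z^N$ dominant if it is weakly decreasing.

One has $\ell(t_\nu)=\sum_{i<j}|\nu_i-\nu_j|$. If $\nu$ is dominant and $w\in W$, then $\ell(t_\nu w)=\ell(t_\nu)+\ell(w)$. Therefore
$$T_{t_\nu}T_w=T_wT_{t_{w^{-1}\nu}}.\tag1$$

We recall Bernstein's presentation [L2]. The elements $x^\nu=v^{-\ell(t_\nu)}T_{t_\nu}$, for $\nu$ dominant, extend to an embedding of $\mathbb F[x_1^{\pm1},\dots,x_N^{\pm1}]$ in $\mathcal H$. An $s_i$-invariant polynomial commutes with $T_i$, and symmetric polynomials are central. For $1\le i<N$ put
$$\bar\pi_if=\frac{f-s_if}{x_i/x_{i+1}-1},\qquad \pi_i=\bar\pi_i+1,\qquad \mathcal D_i=(1-q^{-1})\bar\pi_i+q^{-1}s_i .$$
Then $\pi_i\bar\pi_i=\bar\pi_i\pi_i=0$. Modulo $(T_i-q)\mathcal H$,
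$$fT_i^{-1}\equiv\mathcal D_if,\qquad fT_i\equiv q(\mathcal D_i+1-q^{-1})f .\tag2$$

Let $c=\big(\sum_{w\in W}q^{-\ell(w)}\big)^{-1}$ and $\mathbf e=c\sum_{w\in W}T_w^{-1}$. This is the idempotent with $\mathbf eT_i=T_i\mathbf e=q\mathbf e$ for $1\le i<N$. The map $f\mapsto\mathbf ef$ is injective on Laurent polynomials.

**1.2.** Define three vector spaces, each with a basis $\{f_\tau\}$:

- for $M_0$, $\tau$ runs over the diagrams without signs;
- for $M_+$, $\tau$ runs over the diagrams with signs;
- for $M_-$, $\tau$ runs over the diagrams without fixed points.

In each space put $T_\theta f_\tau=f_{\theta\cdot\tau}$. In the cases (a) and (b) of §0.2 put, respectively,
$$T_if_\tau=f_{s_i\cdot\tau},\qquad T_if_\tau=qf_{s_i\cdot\tau}+(q-1)f_\tau .$$
Now suppose $\tau(i)=i+1$. Denote the diagrams obtained by opening this arc by $\tau^\circ$ in $M_0$, and by $\tau^{+-},\tau^{-+}$ in $M_+$. Put
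$$\begin{aligned}
M_0:&\quad T_if_\tau=(q-v-1)f_\tau+(q-v)f_{\tau^\circ},&& T_if_{\tau^\circ}=vf_{\tau^\circ}+(v+1)f_\tau;\\
M_+:&\quad T_if_\tau=(q-2)f_\tau+(q-1)(f_{\tau^{+-}}+f_{\tau^{-+}}),&& T_if_{\tau^{\pm\mp}}=f_{\tau^{\mp\pm}}+f_\tau;\\
M_-:&\quad T_if_\tau=qf_\tau .
\end{aligned}$$
Finally, in $M_+$ let $T_i$ act by $q$ when $i,i+1$ are fixed points of equal sign.

In $M_0$ and $M_+$, the terms of these formulas are the steps of §0.2 in the spin and tensor cases. In $M_-$ they are the steps that create no fixed point. *Every coefficient is a monic polynomial in $v$ whose degree is the degree of the step.*

**Proposition 1.1.** *These formulas define $\mathcal H$-modules.*

**Proof.** Let $E/F$ be a quadratic extension of local fields of odd residue characteristic. Let $q$ be the order of the residue field of $E$, let $\varpi$ be a uniformizer of $E$, and let $\epsilon$ be a unit of $F$. Consider pairs $(g,L)$, where $g$ is a semilinear map of $E^N$ with $g^2=\epsilon$, and $L=(L_i)$ is a complete chain of lattices with $L_{i-N}=\varpi L_i$.

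The Hecke algebra acts on functions of such pairs. The operator $T_i$ sums over the $q$ chains that differ from $L$ exactly in the positions congruent to $i$, and $T_\theta$ renumbers the chain.

The relative position of $L$ and $gL$ is an involution $\tau$. It satisfies $\tau(i)=j$ exactly when
$$(L_i\cap gL_j)/(L_{i-1}\cap gL_j+L_i\cap gL_{j-1})\ne0 .$$
If $\tau(i)=i$, then $g$ acts on this line. We make three choices.

- For $M_0$, take $E/F$ unramified and $\epsilon=1$.
- For $M_+$, take $E/F$ ramified, $\bar\varpi=-\varpi$ and $\epsilon=1$. Then $g$ acts on the line at a fixed point by a sign, and the signs at $i$ and $i-N$ are opposite.
- For $M_-$, take the same ramified extension and let $\epsilon$ be a nonsquare. Then there are no fixed points.

Monomial maps $g$ realize all the diagrams in question. Let $f_\tau$ be the characteristic function of the pairs with diagram $\tau$.

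Suppose $\tau$ does not preserve $\{i,i+1\}$. Then the lengths of $\tau$ and $s_i\cdot\tau$ differ by $2$. If $\tau$ is the shorter, all $q$ neighbours of $L$ have relative position $s_i\cdot\tau$. If $\tau$ is the longer, there is a neighbour $L'$ whose position relative to $gL$ is shorter than $\tau$. The position of $L'$ relative to $gL'$ is an involution, so it is $s_i\cdot\tau$. The signs are carried along, because the action of $g$ on
$$(L_{i+1}\cap gL_{i+1})/(L_{i-1}\cap gL_{i+1}+L_{i+1}\cap gL_{i-1})$$
does not involve $L_i$. This gives the formulas in cases (a) and (b).

Suppose $\tau$ preserves $\{i,i+1\}$. Then the last space is the plane $L_{i+1}/L_{i-1}$. The points $i,i+1$ are fixed exactly when the line $L_i/L_{i-1}$ is $g$-stable. Among the $q+1$ lines, the number of stable ones is $v+1$ for $M_0$, is $2$ or $q+1$ for $M_+$, and is $0$ for $M_-$. This gives the remaining formulas.

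The relations of $\mathcal H$ thus hold for infinitely many values of $v$, and hence identically. QED

Let $M$ be any of the three modules. Let $w_0$ be the longest element of $W$. Make the $f_\tau$ orthogonal, with
$$\langle f_\tau,f_\tau\rangle=v^{\ell(\tau)-\ell(w_0)}\,b^{k},\tag3$$
where $2k$ is the number of fixed points in a period. Here $b=(v+1)/(v-1)$ in $M_0$ and $b=(v-v^{-1})^{-1}$ in $M_+$.

The formulas show that $T_{\tilde w}$ has adjoint $T_{\tilde w^{-1}}$. By (1) with $w=w_0$, a symmetric polynomial $g(x)$ has adjoint $g(x^{-1})$. Define a second symmetric form by
$$(a,a')=\langle\mathbf ea,a'\rangle .$$

Formula (a) also gives
$$T_{\tilde w}f_\tau=f_{\tilde w\cdot\tau}\quad\text{if}\quad \ell(\tilde w\cdot\tau)=\ell(\tau)+2\ell(\tilde w).\tag4$$

**1.3.** Put $i^*=N+1-i$. Restriction to the torus of $\mathfrak k$ sends $x_i$ to $u_i$ and $x_{i^*}$ to $u_i^{-1}$ for $i\le n$. We denote restriction by a bar. Call $y\in\mathbb Z^n$ dominant if $y_1\ge\dots\ge y_n\ge0$.

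Let $\tau_y$ be the diagram with $\tau_y(i)=i^*+Ny_i$ for $i\le n$. If $y$ is dominant, then $\ell(\tau_y)=\ell(w_0)+2h(y)$.

Let $m=f_{w_0}$. For dominant $\nu$ one has $t_\nu\cdot w_0=\tau_{\bar\nu}$ and $\ell(t_\nu)=h(\bar\nu)$. Hence (4) shows that $x^\nu m$ depends only on $\bar\nu$. This is first seen for dominant $\nu$, and then follows for all $\nu$. Write $x^\nu m=m_{\bar\nu}$. Polynomials in $u$ therefore act on the span of the $m_y$, and
$$f_{\tau_y}=v^{h(y)}m_y,\qquad \langle m_y,m_y\rangle=1\qquad(y\text{ dominant}).$$

Let $W_B$ be the group of signed permutations. Its simple reflections are $\mathsf s_1,\dots,\mathsf s_n$, where $\mathsf s_n$ changes the last sign. Let $\varsigma$ be the character of $W_B$ with $\varsigma(\mathsf s_i)=-1$ for $i<n$. The value $\varsigma(\mathsf s_n)$, a vector $\delta$ and a polynomial $p$ depend on the module:

| module | $\varsigma(\mathsf s_n)$ | $\delta$ | $p(u)$ |
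|---|---|---|---|
| $M_0$ | $+1$ | $\rho+(\frac12,\dots,\frac12)$ | $1-v^{-1}u$ |
| $M_+$ | $+1$ | $\rho+(1,\dots,1)$ | $1-q^{-1}u^2$ |
| $M_-$ | $-1$ | $\rho+(1,\dots,1)$ | $1-q^{-1}u^2$ |

Put $w\bullet y=w(y+\delta)-\delta$. Put $p_i=1-q^{-1}u_i/u_{i+1}$ for $i<n$, and $p_n=p(u_n)$.

**Proposition 1.2.** *For all $y\in\mathbb Z^n$ and $1\le i\le n$,*
$$\mathbf e\,p_i\,m_{\mathsf s_i\bullet y}=\varsigma(\mathsf s_i)\,\mathbf e\,p_i\,m_y.\tag5$$

**Proof.** With $x^\alpha=x_i/x_{i+1}$ one has
$$(\mathcal D_i-q^{-1})f=(1-q^{-1}x^\alpha)\bar\pi_if,\qquad \bar\pi_i(x^{\nu+\alpha}-x^\nu)=x^\nu+x^{s_i\nu-\alpha}.\tag6$$

Let $i<n$. By (b), $T_im=T_{N-i}m$. If $f$ involves only $x_1,\dots,x_n$, then $\mathcal D_{N-i}f=q^{-1}f$. So (2) gives $\mathbf e\,((\mathcal D_i-q^{-1})f)\,m=0$, and (5) follows from (6). The same argument treats $i=n$ in $M_-$, where $T_nm=qm$.

It remains to treat $i=n$ in $M_0$ and $M_+$. Write $T=T_n$, and let $\equiv$ denote congruence modulo $(T-q)M$. Let $c_{ab}$ be the basis vector of the involution $w_0s_n$ with signs $a,b$ at $n,n+1$. In $M_0$ the signs are to be ignored.

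Put $\omega=(1^n,0^n)$ and $\omega'=(1^{n-1},0^{n+1})$. The elements $t_{\omega'}$ and $s_nt_\omega$ both have length $n^2-1$. They conjugate $w_0s_n$ to the same involution, raising its length by $2(n^2-1)$. The first preserves the signs $(a,b)$, and the second changes them to $(b,-a)$. By (4),
$$x^\omega c_{ab}=v^{-1}Tx^{\omega'}c_{b,-a}.$$
Since $x^{\omega'}$ commutes with $T$, this says
$$x_nc_{ab}=v^{-1}Tc_{b,-a}.$$

In $M_0$ let $c'$ be the single vector $c_{ab}$. Then $x_nc'\equiv vc'$. In $M_+$ let $c'=c_{+-}+c_{-+}$. Here $x_nc_{a,-a}=vc_{-a,-a}$, so $x_n^2c'=Tc'\equiv qc'$. In both modules, therefore, $p(x_n)c'\equiv0$.

Let $d=v$ in $M_0$ and $d=1$ in $M_+$. The formulas of §1.2 give
$$(qT^{-1}+d)m=(q-d)c' .$$
By (2) it follows that $\big((q\mathcal D_n+d)p(x_n)\big)m\equiv0$. Now
$$\mathcal D_n1=q^{-1},\qquad \mathcal D_nx_n=x_{n+1},\qquad \mathcal D_nx_n^2=x_{n+1}^2+(1-q^{-1})x_nx_{n+1}.$$
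Hence the restriction of $(q\mathcal D_n+d)p(x_n)$ is $d\,(1-u_n^{-2\delta_n})\,p_n$.

The resulting congruence may be multiplied by any $\mathsf s_n$-invariant polynomial. This proves (5), because $u^y-u^{\mathsf s_n\bullet y}$ is the product of $1-u_n^{-2\delta_n}$ with such a polynomial. QED

## 2. The branching law

**2.1.** Expand elements of $\mathbb F$ in powers of $v^{-1}$.

**Theorem 2.1.** *For all $y,y'\in\mathbb Z^n$, the number $(m_y,m_{y'})$ lies in $\mathbb Z[[v^{-1}]]$. Its constant term is*
$$\sum_{w\in W_B}\varsigma(w)\,[\,w\bullet y'=y\,].$$

**Remark 2.2.** Let $f\in\mathbb Z[x^{\pm1}]$ and suppose $y'+\delta=\mu+\rho$. Apply Weyl's character formula for $\mathfrak k$ termwise to $u^{y+\delta-\rho}\bar f$. The theorem says that the constant term of $(fm_y,m_{y'})$ is the multiplicity of $\mu$ in the result, plus $\varsigma(\mathsf s_n)$ times the multiplicity of $\mu^\dagger$. If $f$ is a character of $GL_N$ and $y+\delta=\rho$, these are the branching multiplicities for $\mathfrak k\subset\mathfrak{gl}_N$. We shall need other choices of $f$.

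**2.2. Proof of Theorem 2.1.** Put
$$\Pi=\prod_{i<j}(1-q^{-1}u_i/u_j)(1-q^{-1}u_iu_j)\prod_ip(u_i),\qquad \Pi^\vee(u)=\Pi(u^{-1}).$$
The quotient $\Pi/p_i$ is $\mathsf s_i$-invariant. So (5) gives
$$\mathbf e\,\Pi\, m_{w\bullet y}=\varsigma(w)\,\mathbf e\,\Pi\, m_y\qquad(w\in W_B).\tag7$$
Write $\mathrm{Alt}=\sum_{w\in W_B}\varsigma(w)w$. Call a vector *deep* if it is sufficiently far from all walls of $W_B$.

*Step 1: finiteness.* Fix $\nu\in\mathbb Z^N$ and $a\in M$. One has
$$(m_y,a)=\langle m_{y+\bar\nu},(x^{-\nu})^*\mathbf ea\rangle .\tag8$$
Among the $y$ with $y+\bar\nu$ dominant, only finitely many make (8) nonzero.

Take $\nu$ large and dominant. By (7), the series
$$B(a)=\sum_y(\Pi m_y,a)\,u^{y+\delta}$$
transforms under $W_B$ by $\varsigma$. It is therefore a finite sum. For symmetric $g(x)$, the formula for the adjoint gives $B(ga)=\bar gB(a)$.

*Step 2: deep vectors.* Let $y'$ be deep and dominant, and let $y$ be within a fixed distance of the dominant cone. We claim that
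$$(m_y,m_{y'})=c\,[y=y'].\tag9$$

Apply (8) with $\nu$ fixed and large. The arcs of $\tau_{y'}$ are long, so only steps (a) and (b) occur in $(x^{-\nu})^*\mathbf e\,m_{y'}$. This vector thus involves only conjugates of $\tau_{y'}$ by a fixed finite set. If (8) is nonzero, then $y$ is near $y'$ and hence dominant.

Now $T_w^{-1}f_{\tau_{y'}}=f_{w^{-1}\cdot\tau_{y'}}$ for $w\in W$. For $w\neq1$ this diagram is not the longest element of its double coset under $W$, whereas $\tau_y$ is. This proves (9). It follows that
$$B(m_{y'})=c\,\mathrm{Alt}(\Pi^\vee u^{y'+\delta})\qquad(y'\text{ deep and dominant}).$$

*Step 3: all vectors.* For $f\in\mathbb F[u^{\pm1}]$ put
$$R(f)=B(\Pi fm)-c\,\Pi\,\Pi^\vee\mathrm{Alt}(fu^\delta).$$
The product $\Pi\Pi^\vee$ is $W_B$-invariant, so Step 2 gives $R(u^{y'})=0$ for deep dominant $y'$. By (7) the same holds for all deep $y'$. Also $R(\bar gf)=\bar gR(f)$ for symmetric $g$.

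Given $f$, let $g$ be the $W$-orbit sum of a monomial whose exponents grow very rapidly. Then $\bar g\neq0$, and all exponents of $\bar gf$ are deep. Hence $\bar gR(f)=0$, and so $R(f)=0$.

Since $c$ and $\Pi$ have constant term $1$ in $v^{-1}$, this proves the assertion of the theorem with $(\Pi m_y,\Pi m_{y'})$ in place of $(m_y,m_{y'})$.

*Step 4: removing $\Pi$.* Suppose $y+\delta$ lies on the negative side of the wall of $\mathsf s_i$. Then (5) expresses $\mathbf em_y$ through vectors $\mathbf em_{y_1}$, where $y_1\ne y$ lies on the segment from $y$ to $\mathsf s_iy$. Such a $y_1$ has $h(y_1)>h(y)$ and $|y_1|\le|y|$. Repeating this, we write $\mathbf em_y$ through vectors $\mathbf em_{y_1}$ with $y_1+\delta$ dominant and $h(y_1)\ge h(y)$.

By Step 1, for fixed $a$ the number $(m_y,a)$ therefore vanishes when $h(y)$ is large. Expand $\Pi^{-1}=\sum_\gamma\Pi'_\gamma u^\gamma$. Then
$$(m_y,a)=\sum_\gamma\Pi'_\gamma\,(\Pi m_{y+\gamma},a),$$
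and the sum is finite. Here $\Pi'_0=1$, and the other $\Pi'_\gamma$ lie in $v^{-1}\mathbb Z[v^{-1}]$. Applying this to each argument in turn completes the proof. QED

## 3. A nonsymmetric Littlewood identity

**3.1.** We now use monomials $x^r$ with real exponents. Call $r\in\mathbb R^N$ *generic* if no difference $r_i-r_j$ with $i\ne j$ is an integer. Define
$$D_ix^r=x^{s_ir}\,\frac{1-(x_i/x_{i+1})^{\lceil r_i-r_{i+1}\rceil}}{1-x_i/x_{i+1}} .$$
Suppose $0<|\eta_i-\eta_{i+1}|<1$ and $f$ is a Laurent polynomial. Then
$$D_i(x^\eta f)=\begin{cases}x^{s_i\eta}\,\pi_if&\text{if }\eta_i>\eta_{i+1},\\ x^{s_i\eta}\,\bar\pi_if&\text{if }\eta_i<\eta_{i+1}.\end{cases}\tag{10}$$
In particular $D_i^2=0$ on generic exponents.

For generic $r$, write $r=s_{i_k}\cdots s_{i_1}r^+$ with $r^+$ decreasing and $k$ minimal. Put
$$\mathsf A(r)=D_{i_k}\cdots D_{i_1}x^{r^+}.$$

**Lemma 3.1.** *Let $r=\sigma(\kappa+\eta_0)$, where $\sigma\in W$, $\kappa\in\mathbb Z^N$, and $\eta_0$ is strictly increasing with entries in an interval of length less than $1$. Let $e(\kappa,\sigma)$ be the number of pairs $p<p'$ with $\sigma(p)>\sigma(p')$ and $\kappa_p\le\kappa_{p'}$. Then*
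$$\mathbf e\,T_{t_\kappa}T_\sigma^{-1}=v^{\ell(t_\kappa)-2e(\kappa,\sigma)}\,\mathbf e\,P,$$
*where $P$ has coefficients in $\mathbb Z[q^{-1}]$ and reduces modulo $q^{-1}$ to $x^{-\sigma\eta_0}\mathsf A(r)$.*

**Proof.** If $r$ is decreasing, then $\sigma\kappa$ is dominant and $e(\kappa,\sigma)=\ell(\sigma)$. So (1) gives the assertion with $P=x^{\sigma\kappa}$.

Suppose the assertion holds for $r$, and $r_i>r_{i+1}$. Replace $\sigma$ by $s_i\sigma$.

If $s_i\sigma>\sigma$, the left side is multiplied on the right by $T_i^{-1}$. The number $e(\kappa,\sigma)$ is unchanged, and (2) applies $\bar\pi_i$ to the reduction of $P$.

If $s_i\sigma<\sigma$, the left side is multiplied by $T_i$. The number $e(\kappa,\sigma)$ drops by $1$, and (2) applies $\pi_i$.

Both cases agree with (10). QED

Since $P$ is unique, $\mathsf A(r)$ does not depend on the reduced word. Consequently
$$D_i\mathsf A(r)=\mathsf A(s_ir)\ \text{ if } r_i>r_{i+1},\qquad D_i\mathsf A(r)=0\ \text{ otherwise}.\tag{11}$$

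The exponents of $D_ix^{r'}$ lie between $r'$ and $s_ir'$. Write $r=wr^+$. By induction, the exponents of $\mathsf A(r)$ lie in the convex hull of the points $w'r^+$ with $w'\le w$, and $x^r$ has coefficient $1$. Thus $\mathsf A(r)$ is *triangular*: every other exponent exceeds $r$ by a sum of positive roots.

Let CT denote the constant term in $x$, and let $\Delta=\prod_{i<j}(1-x_i/x_j)$. The operators $\pi_i,\bar\pi_i$ are self-adjoint for the pairing $\mathrm{CT}(fg\Delta)$. The corresponding fact for Demazure operators holds in every root system.

**Lemma 3.2.** *If $r,r'$ are generic and $r+r'\in\mathbb Z^N$, then $\mathrm{CT}\big(\mathsf A(r)\mathsf A(r')\Delta\big)=[r+r'=0]$.*

**Proof.** Suppose $r+r'$ increases from position $i$ to position $i+1$. Then so does one of $r,r'$, say $r$. Write $\mathsf A(r)=D_i\mathsf A(s_ir)$ and move $D_i$ to the other factor, using (10). By (11) the pairing is either zero or equal to the pairing for $s_ir,s_ir'$. We may therefore assume that $r+r'$ is dominant, and then the lemma follows from triangularity. QED

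**3.2.** Put
$$F=\prod_{i<j,\ i+j\le N}(1-x_ix_j)^{-1}.$$
The monomials $x_ix_j$ occurring here restrict exactly to the positive roots of $\mathfrak k$. Let $\Gamma$ be the set of vectors
$$\gamma=(k_1,\dots,k_{n-1},0,k_{n-1},\dots,k_1,0),\qquad k_i\in\mathbb Z_+ .$$

Choose sufficiently general numbers $\frac12>c_0>c_1>\dots>c_{n-1}>\frac14$ and a very small $a>0$. Define $\eta$ by
$$\eta_i=c_i-a,\quad \eta_{N-i}=c_i\quad(1\le i<n),\qquad 0<\eta_N<\eta_n<\tfrac18 .\tag{12}$$

**Theorem 3.3.** *One has* $x^\eta F=\sum_{\gamma\in\Gamma}\mathsf A(\gamma+\eta)$.

**Proof.** The elements $x^{-\eta}\mathsf A(\gamma+\eta)$ with $\gamma\in\mathbb Z_+^N$ are homogeneous polynomials. By triangularity they form a basis of $\mathbb Z[x]$. Fix $\gamma\in\mathbb Z_+^N$, and put $r=-\gamma-\eta$ and $f=x^\eta\mathsf A(r)$. By Lemma 3.2 we must show that
$$\mathrm{CT}(fF\Delta)=[\gamma\in\Gamma].$$

*Eliminating variables.* The element $f$ is a polynomial in the $x_i^{-1}$. Taking the constant term in $x_N$ sets $x_N^{-1}=0$.

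Next take the constant term in $x_{N-k}$, for $k=1,\dots,n-1$ in turn. At stage $k$, the only remaining factor of $F$ containing this variable is $(1-x_kx_{N-k})^{-1}$. So we substitute $x_{N-k}^{-1}=x_k$. The factors $1-x_i/x_{N-k}$ of $\Delta$ then cancel the remaining factors $(1-x_kx_i)^{-1}$ of $F$, and leave $\prod_{i\le k}(1-x_ix_k)$.

Finally, the constant term in $x_n$ sets $x_n^{-1}=0$.

Put $m=n-1$ and renumber the variables other than $x_n,x_N$ as $x_1,\dots,x_{2m}$. We have shown that $\mathrm{CT}(fF\Delta)=\phi(f|_{x_N^{-1}=x_n^{-1}=0})$, where
$$\phi(g)=\mathrm{CT}\Big(g|_{x_{2m+1-i}=x_i^{-1}}\prod_{i<j\le m}(1-x_i/x_j)\prod_{i\le j\le m}(1-x_ix_j)\Big).$$
The product runs over the positive roots of type $C_m$.

*Deleting two entries.* Let $\eta_p$ be the smallest entry of $\eta$. No coordinate of an exponent of $\mathsf A(r)$ exceeds $\max_j r_j$. So $f|_{x_p^{-1}=0}$ vanishes unless $\gamma_p=0$.

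If $\gamma_p=0$, then $r_p$ is the largest entry of $r$. Let $\hat r$ be $r$ with this entry deleted. Then
$$\mathsf A(r)=D_{p-1}\cdots D_1\big(x_1^{r_p}\mathsf A(\hat r)\big),$$
where $\mathsf A(\hat r)$ is taken in $x_2,\dots,x_N$. Each $D_i$ here acts as $\pi_i$. For a polynomial $g$ in the inverse variables, $\pi_ig$ and $s_ig$ agree at $x_{i+1}^{-1}=0$. Hence setting $x_p^{-1}=0$ simply deletes the $p$-th entry.

Apply this with $p=N$ and then with $p=n$. We may now assume that $r$ has $2m$ entries, with
$$r_i\equiv-c_i+a,\qquad r_{2m+1-i}\equiv-c_i\pmod{\mathbb Z}.$$
Let $d_i=r_i-r_{2m+1-i}-a$, an integer. Write $\Phi(r)$ for $\phi$ applied to the Laurent polynomial part of $\mathsf A(r)$. We prove that $\Phi(r)=[d=0]$, allowing the $c_i$ to occur in any order.

*Sorting.* For $i<m$, both $\pi_i$ and $\pi_{2m-i}$ restrict to the Demazure operator of the $i$-th simple root of $C_m$. They act on the two factors of a product in the variables $x_i,x_{i+1}$ and $x_{2m-i},x_{2m-i+1}$. Self-adjointness gives
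$$\phi\pi_i=\phi\pi_{2m-i},\qquad \phi\bar\pi_i=\phi\bar\pi_{2m-i},\qquad \phi\bar\pi_m=0 .$$

Suppose $d_i<d_{i+1}$. Then $r$ increases at position $i$ or at position $2m-i$, say at $i$. Write $\mathsf A(r)=D_i\mathsf A(s_ir)$. On $\mathsf A(s_ir)$, the operators $D_i$ and $D_{2m-i}$ fall under the same case of (10). By (11), $\Phi(r)$ is zero or equals $\Phi(s_is_{2m-i}r)$. So we may assume that $d$ is weakly decreasing.

If $d_m<0$, the polynomial part of $\mathsf A(r)$ lies in the image of $\bar\pi_m$, and $\Phi(r)=0$. Otherwise $d$ is dominant for $C_m$, and triangularity gives $\Phi(r)=[d=0]$. QED

**3.3.** Weights with $\lambda_n=0$ require this identity for a different $\eta$. The polynomial $x^{-r}\mathsf A(r)$ is locally constant on the generic set, so we examine how it changes across a wall.

**Lemma 3.4.** *Let $r$ cross the hyperplane $r_j-r_i=k$, where $i<j$ and $k\in\mathbb Z$, at a point lying on no other such hyperplane. Then $x^{-r}\mathsf A(r)$ does not change in either of the following cases:*

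1. *$k\le0$;*
2. *there is an index $p$ with $i<p<j$ and $r_i<r_p<r_j$.*

**Proof.** The polynomial depends only on the reduced word and on the integers $\lceil r_{j'}-r_{i'}\rceil$ for the pairs that the word exchanges. If $k<0$, the pair $i,j$ is not exchanged. If $k=0$, it is exchanged on one side only. On that side we may exchange it first, which merely replaces $x^{r^+}$ by $x^{sr^+}$ for a simple reflection $s$.

Let $k>0$. At the wall, the two limiting forms of the operator that exchanges $r_i$ and $r_j$ differ by the identity. So the change is obtained by omitting this letter from the word. The other letters involve non-integral differences, and we may perturb $r$ to be generic in evaluating them. If $p$ exists, the shortened word is not reduced, and it gives zero by (11). QED

Define $\sigma\in W$ by
$$\sigma(2j-1)=n+j\quad(1\le j\le n),\qquad \sigma(2j)=n-j\quad(1\le j<n),\qquad \sigma(N)=n .$$
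With $\eta_0$ as in Lemma 3.1, put
$$E_l=x^{-\sigma\eta_0}\mathsf A\big(\sigma(\kappa(l)+\eta_0)\big).$$

**Theorem 3.5.** *One has*
$$x_{n+1}\cdots x_N\prod_{i<j,\ i+j\le N}(1-zx_ix_j)^{-1}=\sum_l z^{|l|}E_l .$$

**Proof.** We move $\eta$ from (12) in three stages. We claim that $x^{-\eta}\mathsf A(r)$, for $r=\gamma+\eta$ and $\gamma\in\Gamma$, never changes.

First raise $\eta_N$ to $c_0$. Since $\gamma_N=0$, only walls with $k\le0$ are crossed.

Next lower $\eta_n$ to $c_*-1$, where $c_*$ is slightly larger than $c_0$. No wall is crossed.

Finally increase $a$ to $1-\varepsilon$, with $\varepsilon>0$ very small. For pairs $i<j=n$, only walls with $k\le0$ are crossed, because $\gamma_n=0$. Consider pairs $i<n<j$. The pair with $j=N-i$ meets no wall. For the other pairs, suppose $r_j-r_i\ge1$.

- If $j<N-i$, take $p=N-j$. Then $i<p<j$ and $r_p=r_j-a$.
- If $j>N-i$, take $p=N-i$. Then $i<p<j$ and $r_p=r_i+a$.

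Since $0<a<1$, Lemma 3.4 applies in both cases. This proves the claim, so Theorem 3.3 holds for the final $\eta$.

For this $\eta$,
$$\eta+(1^n,0^n)=(c_1+\varepsilon,\dots,c_{n-1}+\varepsilon,\ c_*,\ c_{n-1},\dots,c_1,c_0).$$
This vector is $\sigma\eta_0$ with $\eta_0$ increasing. Also $\gamma+(0^n,1^n)=\sigma\kappa(l)$, where $l_j=k_{n-j}$ for $j<n$.

Multiply the identity of Theorem 3.3 by $x_1\cdots x_N$. Since $E_l$ is homogeneous of degree $n+2|l|$, the variable $z$ may be inserted. QED

## 4. Proof of Theorem 0.1

**4.1.** Take $M=M_0$ in the spin case and $M=M_+$ in the tensor case. In the tensor case with $\lambda_n,\mu_n>0$, we also use $M=M_-$.

Let $y,y'$ be as in §0.3. Both are dominant integer vectors, and
$$y+\delta-(1^n)=\lambda+\rho,\qquad y'+\delta-\bar\varrho=\mu+\rho .\tag{13}$$
Let $f_{\rm in}$ and $f_{\rm out}$ be the sums of the basis vectors of the initial and of the final diagrams.

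**Lemma 4.1.** *If $y_n>0$, then $f_{\rm in}=T_\sigma^{-1}f_{\tau_y}$. If $y_n=0$, then*
$$(1-q^{-1})f_{\rm in}=\big(T_\sigma^{-1}+q^{-1}T_{s_n\sigma}^{-1}\big)f_{\tau_y}.$$
*The same statements hold for $f_{\rm out}$, with $y'$ and $w_0$ in place of $y$ and $\sigma$.*

**Proof.** Before any arc is opened, the initial diagram is $\sigma^{-1}\cdot\tau_y$ and the final diagram is $w_0\cdot\tau_{y'}$. In case (b) one has $T_i^{-1}f_\tau=f_{s_i\cdot\tau}$. So we check when case (b) occurs.

Put $Y=(y_1,\dots,y_n,-y_n,\dots,-y_1)$, so that $\tau_y(a)=a^*+NY_a$. A reduced word for $\sigma$ rearranges the labels $1,\dots,N$ into the order $\sigma(1),\dots,\sigma(N)$, by exchanging adjacent labels $a<b$. Such an exchange is in case (b) if $Y_a>Y_b$. It is also in case (b) if $Y_a=Y_b$, $b\ne a^*$, and the pair $b^*<a^*$ has not been exchanged.

Among the pairs with $\{a,b\}\cap\{n,n+1\}=\emptyset$, the permutation $\sigma$ exchanges two families. The first is the pairs $a<b<n$. The second is the pairs $a,\,a'^*$ with $a<a'<n$. In neither family is the mirror pair $b^*,a^*$ exchanged, so these exchanges are all in case (b).

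The remaining exchanged pairs are $(n,b)$ with $b>n$, and $(a,n+1)$ with $a<n$. If $y_n>0$, they satisfy $Y_a>Y_b$, and the first assertion follows.

Let $y_n=0$, so that $M=M_+$. Exchange $n$ and $n+1$ first. The vector $(T_n^{-1}+q^{-1})f_{\tau_y}$ is $1-q^{-1}$ times the sum of the two opened diagrams. The labels $n,n+1$ are now fixed points. The label $n$ is later exchanged only with labels $b>n+1$, whose partners always lie to its left. The label $n+1$ is exchanged only with labels $a<n$, whose partners always lie to its right. These exchanges are in case (b) as well.

For $y'$, the only possible equality among the entries of $Y$ is $Y_n=Y_{n+1}=0$. The same argument therefore applies to $w_0$. QED

**4.2.** Fix $l$. Write $\kappa=\kappa(l)$ and $e=e(\kappa,\sigma)$. Lemmas 3.1 and 4.1 give
$$\mathbf e\,T_{t_\kappa}f_{\rm in}=v^{\ell(t_\kappa)-2e+h(y)}\,\mathbf e\,\big(E_l+O(v^{-1})\big)m_y .\tag{14}$$
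Here $O(v^{-1})$ denotes a Laurent polynomial with coefficients in $v^{-1}\mathbb Z[[v^{-1}]]$. When $y_n=0$, the extra term of Lemma 4.1 is absorbed in the error. Indeed $\kappa_1>\kappa_N$, so $e(\kappa,s_n\sigma)=e$.

The composite of the $\bar\pi_i$ along $w_0$ is
$$f\longmapsto \sum_{w\in W}\operatorname{sgn}(w)\,wf\Big/\prod_{i<j}(x_i/x_j-1).$$
It sends $x^\varrho$ to $x^{w_0\varrho}$, whose restriction is $u^{-\bar\varrho}$. So (2) and Lemma 4.1 give
$$\mathbf e\,x^\varrho f_{\rm out}=v^{h(y')}\,\mathbf e\,\big(x^{w_0\varrho}+O(v^{-1})\big)m_{y'} .\tag{15}$$

Let $N_l$ be the sum, over $w\in W_B$, of $\varsigma(w)$ times the coefficient of $u^{w(\mu+\rho)}$ in $u^{y+\delta}\bar E_l$. Theorem 2.1, with (13), (14) and (15), yields
$$(T_{t_\kappa}f_{\rm in},\,x^\varrho f_{\rm out})=v^{\ell(t_\kappa)-2e+h(y)+h(y')}\big(N_l+O(v^{-1})\big).\tag{16}$$
By Theorem 3.5, (13) and (0.1),
$$\sum_lN_l\,z^{|l|}=K_{\mu\lambda}(z)+\varsigma(\mathsf s_n)\,K_{\mu^\dagger\lambda}(z).\tag{17}$$

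**4.3.** We now compute the left side of (16) in terms of walks. The element $t_{-\varrho}$ is the longest in $t_{-\varrho}W$, so
$$T_{t_{-\varrho}}\mathbf e=c\sum_{\tilde w\in t_{-\varrho}W}T_{\tilde w}.$$
Hence the left side of (16) equals
$$c\,v^{-\ell(t_\varrho)}\sum_{\tilde w\in t_{-\varrho}W}\langle T_{\tilde w}T_{t_\kappa}f_{\rm in},\,f_{\rm out}\rangle .$$

Expand this by the formulas of §1.2. Each walk of type $l$ contributes a monic polynomial in $v$, whose degree is the degree of the walk, times the value (3) of its final diagram. In $M_-$ only the unsigned walks occur. For a final diagram, (3) equals $v^{2h(y')-2\ell(w_0)}(1+O(v^{-1}))$, whether or not an arc was opened.

All leading coefficients are $1$, so the walks of highest degree cannot cancel. Comparison with (16) shows that every walk has degree at most
$$\ell(t_\kappa)-2e+h(y-y')+\ell(t_\varrho)+2\ell(w_0),\tag{18}$$
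and that exactly $N_l$ walks attain this degree.

It remains to identify (18). The definitions of $\sigma$ and $\kappa$ give
$$e=\sum_{i<j<n}\big([l_i<l_j]+[l_i\le l_j]\big),\qquad \ell(t_\kappa)=n+\sum_{i<j}\big(4|l_i-l_j|+2[l_i=l_j]\big).$$
Also $y-y'=\lambda-\mu-2\rho$ and $\ell(t_\varrho)-h(2\rho)=n^2$, while $2\ell(w_0)=N(N-1)$. Thus (18) equals the number $D(l)$ of (0.2).

Each $N_l$ is nonnegative and (17) is a polynomial. So there are finitely many extremal walks.

In the spin case, (17) says that the extremal walks have total weight $K_{\mu\lambda}+K_{\mu^\dagger\lambda}$. The coordinate sums of $\mu$ and $\mu^\dagger$ differ by an odd integer, so only one of $\mu-\lambda$ and $\mu^\dagger-\lambda$ lies in the root lattice. This proves part 1.

In the tensor case, (17) for $M_+$ gives
$$U+2S=K_{\mu\lambda}+K_{\mu^\dagger\lambda}.$$
If $\lambda_n,\mu_n>0$, then (17) for $M_-$ gives
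$$U=K_{\mu\lambda}-K_{\mu^\dagger\lambda}.$$
If $\lambda_n=0$ or $\mu_n=0$, the last equation still holds, since every walk is signed and $K_{\mu\lambda}=K_{\mu^\dagger\lambda}$. Solving the two equations proves part 2. QED

## References

[B] R. K. Brylinski, Limits of weight spaces, Lusztig's $q$-analogs, and fiberings of adjoint orbits, *J. Amer. Math. Soc.* **2** (1989).

[BHMPS] J. Blasiak, M. Haiman, J. Morse, A. Pun and G. Seelinger, A shuffle theorem for paths under any line, *Forum Math. Pi* **11** (2023).

[CKL] H. Choi, D. Kim and S. J. Lee, Lusztig $q$-weight multiplicities and Kirillov–Reshetikhin crystals, arXiv:2412.20757.

[CY] T.-H. Chen and L. Yi, Singularities of orbit closures in loop spaces of symmetric varieties II: twisted cases, arXiv:2609.39079.

[FKM] E. Feigin, A. Khoroshkin and I. Makedonskyi, Cauchy identities for staircase matrices, arXiv:2411.03117.

[GL] S. Gaussent and P. Littelmann, LS galleries, the path model, and MV cycles, *Duke Math. J.* **127** (2005).

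[JK] I.-S. Jang and J.-H. Kwon, Flagged Littlewood–Richardson tableaux and branching rule for classical groups, *J. Combin. Theory Ser. A* **181** (2021).

[Ka] S. Kato, Spherical functions and a $q$-analogue of Kostant's weight multiplicity formula, *Invent. Math.* **66** (1982).

[K1] B. Kostant, Lie group representations on polynomial rings, *Amer. J. Math.* **85** (1963).

[K2] B. Kostant, A branching law for subgroups fixed by an involution and a noncompact analogue of the Borel–Weil theorem, in *Noncommutative Harmonic Analysis*, Birkhäuser, 2004.

[La] A. Lascoux, Double crystal graphs, in *Studies in Memory of Issai Schur*, Birkhäuser, 2003.

[LS] A. Lascoux and M.-P. Schützenberger, Sur une conjecture de H. O. Foulkes, *C. R. Acad. Sci. Paris* **286** (1978).

[LOS] C. Lecouvey, M. Okado and M. Shimozono, Affine crystals, one-dimensional sums and parabolic Lusztig $q$-analogues, *Math. Z.* **271** (2012).

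[L1] G. Lusztig, Singularities, character formulas, and a $q$-analog of weight multiplicities, *Astérisque* **101–102** (1983).

[L2] G. Lusztig, Affine Hecke algebras and their graded version, *J. Amer. Math. Soc.* **2** (1989).

[LV1] G. Lusztig and D. Vogan, Singularities of closures of $K$-orbits on flag manifolds, *Invent. Math.* **71** (1983).

[LV2] G. Lusztig and D. Vogan, Hecke algebras and involutions in Weyl groups, *Bull. Inst. Math. Acad. Sin.* **7** (2012).

[O] O. Offen, Relative spherical functions on $\wp$-adic symmetric spaces (three cases), *Pacific J. Math.* **215** (2004).

[RV1] E. Rains and M. Vazirani, Vanishing integrals of Macdonald and Koornwinder polynomials, *Transform. Groups* **12** (2007).

[RV2] E. Rains and M. Vazirani, Deformations of permutation representations of Coxeter groups, *J. Algebraic Combin.* **37** (2013).

[SSV] S. Sahi, J. Stokman and V. Venkateswaran, Quasi-polynomial representations of double affine Hecke algebras, arXiv:2204.13729.
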